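\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\zp}{{\mathbb Z}_p}
\newcommand{\qp}{{\mathbb Q}_p}
\newcommand{\op}{{\mathcal O}}
\newcommand{\kp}{\kappa}
\newcommand{\ipalg}{{\mathfrak m}^{\mathrm{alg}}}
\newcommand{\ord}{\mathrm{ord}_x}
\newcommand{\snc}{\mathcal{S}_0}
\newcommand{\gnc}{\mathcal{G}_0}
\newcommand{\Llf}{\Lambda_f}
\newcommand{\opx}{\op[\![x]\!]}
\newcommand{\kpx}{\kp[\![x]\!]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{Torsion series and formal groups of commuting dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sarkis and Specter showed that a minimal height-one commuting pair of power series over $\zp$ commutes with a torsion series of maximal order, provided that the points of the dynamical system generate Galois extensions. We give a short proof that rests only on Weierstrass preparation and does not use the Galois hypothesis. The first nonintegral term of the associated formal group law would produce a nonconstant series in characteristic $p$ fixed by an automorphism of infinite order, and no such series exists. The argument works in every finite height and over every finite extension of $\qp$.
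\end{abstract}

\maketitle

\section{Introduction}

The commuting power series studied in $p$-adic dynamics are endomorphisms of a formal group law with coefficients in a $p$-adic field, and the central problem is to decide when those coefficients are integers. This problem has been approached through fields of norms, through $p$-adic Hodge theory, and through analysis on $p$-adic discs. In this note we approach it by reducing one functional equation modulo the maximal ideal. The outcome is an elementary proof of the main theorem of Sarkis and Specter \cite{SS}, which is the same for all primes.

\subsection{Notation and motivation}

Our notation is largely that of \cite{Lubin} and \cite{SS}. For a ring $R$, write $\snc(R)$ for the set of series in $xR[\![x]\!]$ with nonzero linear coefficient, and $\gnc(R)$ for the group, under composition, of those whose linear coefficient is a unit. The $n$th iterate of $g$ is $g^{\circ n}$. Applied to a series, the words {\sl invertible} and {\sl torsion} refer to composition, while {\sl unit} refers to multiplication.

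Fix a finite extension $K$ of $\qp$, with integers $\op$, uniformizer $\varpi$, and residue field $\kp$. A reader interested only in the theorem of \cite{SS} may take $\op=\zp$ and $\varpi=p$ throughout. Roots and fixed points are always taken in the open unit disc $\ipalg$ of an algebraic closure of $K$. The reduction of $g\in\opx$ is written $\bar g\in\kpx$, and its order of vanishing $\ord(\bar g)$ is the {\sl Weierstrass degree} of $g$.

The one outside result that our proofs require is the {\sl Weierstrass Preparation Theorem} (WPT), for which see \cite[Chapter IV]{Koblitz}: if $\ord(\bar g)=N<\infty$, then $g$ is a unit of $\opx$ times a monic polynomial with reduction $x^N$, and so $g$ has exactly $N$ roots, counted with multiplicity. Dividing by a power of $\varpi$, one sees that every nonzero element of $\opx$ has finitely many roots.

A {\sl commuting pair} consists of a noninvertible $f\in\snc(\op)$ and a nontorsion $u\in\gnc(\op)$ with $f\circ u=u\circ f$. We write $\Llf(n)$ for the set of roots of $f^{\circ n}$, and $\Llf$ for the union of these sets. Let $e$ be the number of roots of unity in $\zp$, so that $e=p-1$ for odd $p$ and $e=2$ for $p=2$.

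Lubin \cite[page 341]{Lubin} proposed that commuting pairs should be accounted for by formal groups. Sarkis \cite{Sarkis10} confirmed this for certain pairs of height one over $\zp$, assuming that a torsion series of order $e$ is also present. Sarkis and Specter then used fields of norms to obtain the torsion series from a Galois condition. Their result \cite[Main Theorem 1.2]{SS} reads as follows.

\begin{thm}\label{thm:SS}
Let $f,u\in\snc(\zp)$ be a commuting pair that is minimal, meaning that $\ord(\bar f)=p$, that $v_p(f'(0))=1$, and that $v_p(u'(0)-1)$ equals $1$ if $p>2$ and $2$ if $p=2$. Assume that every $\pi\in\Llf$ generates a Galois extension of $\qp$. Then some torsion series $z\in\snc(\zp)$ of order $e$ commutes with both $f$ and $u$.
\end{thm}

Specter \cite{Specter} removed the Galois condition by means of crystalline periods. Berger \cite{Berger} treated all finite heights over $\zp$ by $p$-adic analysis, and his argument is the simplest earlier route to Theorem \ref{thm:SS} that we know. Recently Debaisieux \cite{Deb} used integral $p$-adic Hodge theory to treat pairs of height one over $\op$. We prove the following statement, which contains Theorem \ref{thm:SS}.

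\begin{mainthm}\label{thm:main}
Let $f,u\in\snc(\op)$ be a commuting pair such that $\bar f\neq0$ and $f'(0)$ is a uniformizer of $\op$. Then $f$ and $u$ are endomorphisms of a formal group law over $\op$, and they commute with a torsion series $z\in\gnc(\op)$ of order $e$.
\end{mainthm}

\begin{remark}\label{remark:plan}
Let $L$ be Lubin's logarithm of $f$, and put
$$F(x,y)=L^{\circ-1}(L(x)+L(y))=\sum_{j\geq0}F_j(x)y^j.$$
The torsion series comes at once from the integrality of $F$. We take the framework for proving this from Berger \cite{Berger}: the series $L'$ is integral, so each $F_j$ has bounded denominators, and one removes the denominators by induction on $j$. (See also Li \cite{Li} for an earlier integrality criterion.)

What is new is the inductive step. Berger recognizes $F(x,f^{\circ n}(x))$, for large $n$, as a $p$-adic iterate of $u$. He shows that $\sum_jF_j\cdot(f^{\circ n})^j$ converges on a disc containing the roots of $f^{\circ n}$, divides by $f^{\circ n}$ among the analytic functions on that disc, and lets $n$ tend to infinity. In Proposition \ref{prop:criterion} we replace all of this by reading off the coefficient of $y^j$ in the identity $u(F(x,y))=F(u(x),u(y))$. There are no estimates to make, and so the ramification of $K$ plays no role.
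\end{remark}

\section{Fixed points and reductions}

We need two facts about the reduction of a commuting pair. Both go back to Lubin \cite{Lubin}; we derive them here from a single congruence.

\begin{lemma}\label{lemma:reduction}
Let $f,u\in\snc(\op)$ be a commuting pair with $\bar f\neq0$. Then $\bar f'=0$, and $\bar u$ is nontorsion.
\end{lemma}

\begin{proof}
Put $d=\ord(\bar f)$, so that $2\leq d<\infty$. For $k\geq1$ we have $u^{\circ k}\neq x$, and we may write
$$u^{\circ k}(x)=x+\varpi^mg(x),\qquad m\geq0,\quad g\in x\opx,\quad N=\ord(\bar g)<\infty.$$
Since $u^{\circ k}$ commutes with $f$, we have $f+\varpi^m(g\circ f)=f(x+\varpi^mg)$. Expanding the right side to first order gives
\begin{equation}\label{eq:taylor}
g\circ f\equiv f'g\pmod{\varpi^mg^2\opx}.
\end{equation}
Both $\bar g\circ\bar f$ and $\bar g^2$ vanish to order at least $2N$. Hence $\ord(\bar f')\geq N$.

We claim that $N$ is unbounded as $k$ varies. By WPT, we can choose a root $\pi_1\neq0$ of $f(x)/x$, and then successively a root $\pi_{i+1}$ of $f(x)-\pi_i$. These points are distinct, because $\pi_i\in\Llf(i)\setminus\Llf(i-1)$. Given $n$, the series $u$ permutes the finite set $\Llf(n)$, so some $u^{\circ k}$ fixes $\pi_1,\dots,\pi_n$. For this $k$ the series $g$ has at least $n$ roots, and $N\geq n$ by WPT. This proves the claim, and therefore $\bar f'=0$.

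If $m\geq1$ for some $k$, then \eqref{eq:taylor} now reduces to $\bar g\circ\bar f=0$, whereas $\ord(\bar g\circ\bar f)=dN$ is finite. So $m=0$ for every $k$, which says that $\bar u$ is nontorsion.
\end{proof}

The second conclusion will be used through the following standard fact.

\begin{lemma}\label{lemma:invariants}
Let $\omega\in\gnc(\kp)$ be nontorsion. If $\eta\in x\kpx$ satisfies $\eta\circ\omega=\eta$, then $\eta=0$.
\end{lemma}

\begin{proof}
If $\eta\neq0$, then $\kp((x))$ is an extension of $\kp((\eta))$ of finite degree $\ord(\eta)$. Substitution of $\omega$ for $x$ is an automorphism of this finite extension, and so it has finite order, contrary to hypothesis.
\end{proof}

\section{Logarithms and formal groups}

We first recall the logarithm of \cite[Section 1]{Lubin} and the integrality of its derivative (compare \cite[Lemma 2.2]{Berger}), with proofs.

\begin{lemma}\label{lemma:log}
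Let $f,u\in\snc(\op)$ be a commuting pair, and put $a=f'(0)$ and $\lambda=u'(0)$. There is a series $L\in x+x^2K[\![x]\!]$ such that $L\circ f=aL$ and $L\circ u=\lambda L$. If $f'/a\in\opx$, then $L'\in\opx$.
\end{lemma}

\begin{proof}
For $M=\sum_{n\geq1}c_nx^n$, the equation $M\circ f=aM$ places no condition on $c_1$, and for $n\geq2$ it prescribes $(a-a^n)c_n$ in terms of $c_1,\dots,c_{n-1}$. As $a-a^n\neq0$, there is exactly one solution for each $c_1\in K$. Let $L$ be the one with $c_1=1$. Then $L\circ u$ and $\lambda L$ are both solutions with $c_1=\lambda$, so they are equal.

Write $L'=\sum_{n\geq0}b_nx^n$, where $b_0=1$. Differentiating $L\circ f=aL$ gives $L'=(f'/a)\cdot(L'\circ f)$. If $f'/a\in\opx$, then for $n\geq1$ the coefficient of $x^n$ in this identity expresses $(1-a^n)b_n$ as an $\op$-linear combination of $b_0,\dots,b_{n-1}$. Since $1-a^n\in\op^\times$, every $b_n$ lies in $\op$.
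\end{proof}

The next proposition is the main step of the proof. It makes no reference to $f$.

\begin{prop}\label{prop:criterion}
Let $L\in x+x^2K[\![x]\!]$ and $u\in\gnc(\op)$ satisfy $L\circ u=\lambda L$, where $\lambda=u'(0)$. If $L'\in\opx$ and $\bar u$ is nontorsion, then the formal group law $F(x,y)=L^{\circ-1}(L(x)+L(y))$ has coefficients in $\op$.
\end{prop}

\begin{proof}
Since $\kp$ is finite, we may replace $u$ by an iterate and assume that $\bar\lambda=1$. Write $L'=\sum_{i\geq0}b_ix^i$ and $F=\sum_{j\geq0}F_j(x)y^j$. From $F(x,0)=x$ and $F(0,y)=y$ we get $F_0=x$, and $F_j(0)=0$ for $j\geq2$. The chain rule gives $L'(x)\,\partial F/\partial y=L'(y)\,\partial F/\partial x$, and the coefficient of $y^{j-1}$ in this identity is
\begin{equation}\label{eq:bounded}
jL'F_j=\sum_{i=0}^{j-1}b_{j-1-i}F_i'\qquad(j\geq1).
\end{equation}
In particular $F_1=1/L'$, which is integral because $L'$ is a unit of $\opx$.

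Let $j\geq2$, and assume that $F_0,\dots,F_{j-1}\in\opx$. Put $h=L'F_j$. Then $h(0)=0$, and $jh\in\opx$ by \eqref{eq:bounded}. To complete the induction it suffices to show that $h\in\opx$.

Because $L\circ u=\lambda L$, we have $u(F(x,y))=F(u(x),u(y))$. Let $G=\sum_{i<j}F_i(x)y^i$. Modulo $y^{j+1}$, the two sides are
\begin{align*}
u(F(x,y))&\equiv u(G(x,y))+u'(x)F_j(x)\,y^j,\\
F(u(x),u(y))&\equiv G(u(x),u(y))+\lambda^jF_j(u(x))\,y^j.
\end{align*}
The series $G$ and $u$ are integral, so comparing coefficients of $y^j$ shows that
$$u'F_j-\lambda^j(F_j\circ u)\in\opx.$$
Multiply by the integral series $\lambda^{-1}(L'\circ u)$. Since $(L'\circ u)\,u'=\lambda L'$, the result is
\begin{equation}\label{eq:invariant}
h-\lambda^{j-1}(h\circ u)\in\opx.
\end{equation}

Suppose that $h\notin\opx$. As $jh$ is integral, there is an $r\geq1$ such that $H=\varpi^rh$ lies in $x\opx$ and $\bar H\neq0$. Multiplying \eqref{eq:invariant} by $\varpi^r$ and reducing, we obtain $\bar H=\bar H\circ\bar u$. This contradicts Lemma \ref{lemma:invariants}.
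\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Main Theorem \ref{thm:main}]
Put $a=f'(0)$ and $\lambda=u'(0)$. By Lemma \ref{lemma:reduction}, $\bar u$ is nontorsion and $\bar f'=0$. Since $a$ is a uniformizer, the latter means that $f'/a\in\opx$. The logarithm $L$ of Lemma \ref{lemma:log} therefore satisfies the hypotheses of Proposition \ref{prop:criterion}, and $F(x,y)=L^{\circ-1}(L(x)+L(y))$ is a formal group law over $\op$.

For $c\in K$, put $[c](x)=L^{\circ-1}(cL(x))$. These series are endomorphisms of $F$ over $K$, they satisfy $[c]\circ[c']=[cc']$, and they include $f=[a]$ and $u=[\lambda]$. The recursion $[n+1](x)=F([n](x),x)$ shows that $[n]\in\opx$ for every positive integer $n$. Each coefficient of $[c]$ is a polynomial in $c$, and the positive integers are dense in $\zp$, so $[c]\in\opx$ for every $c\in\zp$.

Let $\zeta\in\zp$ be a primitive $e$th root of unity. Then $z=[\zeta]$ lies in $\gnc(\op)$, has order exactly $e$, and commutes with $f$ and $u$.
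\end{proof}

A minimal pair satisfies the hypotheses of Main Theorem \ref{thm:main} with $\op=\zp$, so Theorem \ref{thm:SS} is now proved as well.

\subsection{Pairs with simple roots}

We close with a by-product that is not needed above. One form of Lubin's conjecture concerns pairs for which the iterates of $f$ have simple roots; see \cite[page 131]{Sarkis05} and \cite{Berger}. In finite height it is known over $\zp$ \cite{Berger}, and for $\ord(\bar f)=p$ when $f'(0)$ is a uniformizer of $\zp$ and $u'(0)\in\zp^\times$ \cite{Deb}. The general case is listed as open in \cite{Deb}. Our proof covers it, once we add a known argument about critical points (compare \cite{Lubin,Berger}).

\begin{cor}
Let $f,u\in\snc(\op)$ be a commuting pair such that $\bar f\neq0$ and the roots of all iterates of $f$ are simple. Then the conclusions of Main Theorem \ref{thm:main} hold.
\end{cor}

\begin{proof}
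The hypothesis that $a=f'(0)$ is a uniformizer served only to show that $f'/a\in\opx$. It is thus enough to prove that $f'$ has no roots, for then, by WPT, $f'$ is a constant times a unit of $\opx$.

Suppose that $f'(\alpha)=0$. The identity $(f'\circ u)\,u'=(u'\circ f)\,f'$, in which $u'$ is a unit, shows that $u$ permutes the finitely many roots of $f'$. So for some $k\geq1$ the series $u^{\circ k}$ fixes $\alpha$, and hence fixes every $f^{\circ n}(\alpha)$. Now $u^{\circ k}\neq x$ has finitely many fixed points, while $f$ strictly increases the valuation of each nonzero point of $\ipalg$. Therefore $f^{\circ n}(\alpha)=0$ for some $n\geq1$. By the chain rule $(f^{\circ n})'(\alpha)=0$ too, so $\alpha$ is a multiple root of $f^{\circ n}$, a contradiction.
\end{proof}

When multiple roots occur, one expects $f$ and $u$ only to be semiconjugate to endomorphisms of a formal group \cite{Berger,Poyeton}. We make no claim about that form of the conjecture.

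\end{document}
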